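\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{stmaryrd}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\theoremstyle{definition} \newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}

\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\kn}{\owedge}
\newcommand{\eps}{\varepsilon}

\title{The optimal integrability of the curvature tensor under lower bounds on the Ricci curvature and the injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
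\maketitle

\begin{abstract}
We study closed Riemannian manifolds of dimension $n\ge4$ whose Ricci curvature and injectivity radius are bounded from below. We prove that on unit balls the full curvature tensor is a priori bounded in the Lorentz space $L^{1,2}$, which lies strictly between $L^1$ and weak $L^1$. In particular, $\int_{B(x,1)}|\Rm|^p\le C(1-p)^{-1/2}$ for $p<1$. We also prove that this is the exact answer. Up to constants, every bounded distribution of values allowed by the $L^{1,2}$ estimate is reached by a $C^{1,\alpha}$-small perturbation of any given metric, and the perturbation preserves strict lower bounds on the Ricci curvature and the injectivity radius. Thus an a priori bound in $L^{1,q}$ holds if and only if $q\ge2$.
\end{abstract}

\section{Introduction and main results}\label{sec1}

Let $M$ be a closed manifold of dimension $n\ge 4$ with a smooth Riemannian metric $g$. We write $\mu$ for the Riemannian measure, $B(x,r)$ for geodesic balls and $\Rm$ for the Riemann curvature tensor. We work in the class of Anderson and Cheeger \cite{AC}. That is, for some constants $K\ge0$ and $i_0>0$,
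\begin{equation}\tag{R}\label{R}
\Ric\ge -Kg,
\end{equation}
and the injectivity radius satisfies
\begin{equation}\tag{I}\label{I}
\inj(M,g)\ge i_0 .
\end{equation}
By \cite{AC}, these assumptions control the first derivatives of $g$ in every $L^p$, $p<\infty$, in harmonic coordinates. We are interested in what they say at second order.

\vspace{.4cm}
\underline{Question}: What is the best integral estimate for $\Rm$ on a unit ball with a constant depending only on $n$, $K$ and $i_0$?

\vspace{.4cm}
Estimates of this type are known under other curvature assumptions. If the sectional curvature is bounded from below, Petrunin \cite{Pet} proved an $L^1$ bound for the scalar curvature, and hence for $\Rm$; see also \cite{LP}. If $|\Ric|$ is bounded and $\mu(B(x,1))\ge v>0$, then $\Rm$ is bounded in $L^2$ by Jiang and Naber \cite{JN}, after the $L^p$ bounds, $p<2$, of Cheeger and Naber \cite{CN}.

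Under the one-sided condition \eqref{R}, the work we know of concerns the Ricci tensor. It is motivated by Yau's problem on the integral of the scalar curvature, for which we refer to Naber's list \cite{Nab}. Jiang and Naber obtained $L^p$ bounds for $\Ric$, $p<1$, on non-collapsed balls (\cite{Nab}, Theorem 2.17; a proof is given in \cite{CM}). The $L^1$ bound on such balls is Conjecture 2.18 in \cite{Nab}. It was recently proved for K\"ahler manifolds \cite{JL}, in dimension three \cite{Y3} and for $\Ric\ge0$ \cite{Yn}. Without a volume bound, Yau's problem has a negative answer \cite{Ch,HZ,Xu}. These results give no upper bound for the Weyl tensor.

Under \eqref{R} and \eqref{I}, the $L^1$ bound for $\Ric$ is elementary, and the whole difficulty lies in the Weyl tensor. In harmonic coordinates $g$ solves an elliptic system with right-hand side in $L^1$. From such an equation Calder\'on--Zygmund theory can give only a weak $L^1$ bound for the second derivatives. The answer to the question turns out to be neither $L^1$ nor weak $L^1$.

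\begin{defi}
Let $1\le q<\infty$. For a measurable function or tensor field $f$ on a measure space $(\Omega,\mu)$ we set
\[
\|f\|_{L^{1,q}(\Omega)}:=\left(\int_0^\infty\big(\lambda\,\mu\{|f|>\lambda\}\big)^q\,\frac{d\lambda}{\lambda}\right)^{1/q},
\]
with the usual modification for $q=\infty$.
\end{defi}

These are the Lorentz quasi-norms. The spaces increase with $q$, from $L^{1,1}=L^1$ to weak $L^1$. Our main result is the following estimate.

\begin{thm}\label{thm1}
Assume \eqref{R} and \eqref{I}. There is a constant $C=C(n,K,i_0)$ such that the following hold for every $x\in M$.
\begin{enumerate}[(i)]
\item $\|\Rm\|_{L^{1,2}(B(x,1))}\le C$.
\item For all $p\in(0,1)$,
\[
\int_{B(x,1)}|\Rm|^p\,d\mu\le \frac{C}{\sqrt{1-p}}.
\]
\item For all $\Lambda\ge2$,
\[
\int_{B(x,1)}\min(|\Rm|,\Lambda)\,d\mu\le C\sqrt{\log\Lambda}.
\]
\end{enumerate}
\end{thm}

A weak $L^1$ bound would give $(ii)$ and $(iii)$ without the square roots. The gain comes from combining the sign in \eqref{R} with the Bianchi identity. We let the heat flow act on the non-negative tensor $\Ric+Kg$. The remainder term in Kato's inequality (cf.\ \cite{HSU}) then gives a quadratic estimate for the oscillation of the direction of this tensor. Next we subtract from $\Rm$ an explicit non-linear function of $\Ric+Kg$, chosen so that the difference solves an elliptic system which sees only that oscillation.

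Other gains of integrability for cone-valued fields with a differential constraint were found by Serre \cite{Se}, by Arroyo-Rabasa et al.\ \cite{ADHRS} and by Guerra, Rai\c{t}\u{a} and Schrecker \cite{GRS}. In our setting the Ricci tensor can concentrate on submanifolds of codimension one or two, and the gain concerns a singular integral of it. The space $L^{1,2}$ also occurs as an endpoint for certain rough operators, see Seeger and Tao \cite{ST}.

Our second result is a converse to Theorem \ref{thm1}.

\begin{thm}\label{thm2}
Suppose that $\Ric_g>\kappa g$ for some $\kappa\in\R$ and that $\inj(M,g)>i_0$. Let $O\subset M$ be open and non-empty. There are constants $c,C>0$, depending only on $g$, $\kappa$ and $O$, with the following property. For every $N\ge1$, all $\delta_1,\dots,\delta_N\ge0$ with $\sum\delta_k^2\le1$ and every $\alpha\in(0,1)$, there are smooth metrics $\tilde g$, arbitrarily close to $g$ in $C^{1,\alpha}$ and equal to $g$ outside $O$, such that
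\begin{enumerate}[(i)]
\item $\Ric_{\tilde g}>\kappa\tilde g$ and $\inj(M,\tilde g)>i_0$;
\item for $k=1,\dots,N$,
\[
\mu_{\tilde g}\big\{x\in O:\ |\Rm_{\tilde g}|\ge c\,2^k\delta_k-C\big\}\ge c\,2^{-k}.
\]
\end{enumerate}
\end{thm}

To interpret $(ii)$, let $f^*$ be the decreasing rearrangement of a function $f$ on $(0,1)$, so that $\|f\|_{L^{1,2}}^2=\int_0^1 sf^*(s)^2ds$. If $\|f\|_{L^{1,2}}\le1$, we may take $\delta_k=2^{-k-1}f^*(2^{-k})$. Then $|\Rm_{\tilde g}|\ge \frac c2 f^*(2^{-k})-C$ on a set of measure at least $c2^{-k}$, for every $k\le N$. So, up to constants, Theorem \ref{thm1} $(i)$ is the only upper restriction which \eqref{R} and \eqref{I} place on the distribution of $|\Rm|$.

The construction is of the kind used for Ornstein's non-inequality \cite{Or}. Its doubling mechanism is that of the staircase laminates of Faraco \cite{Fa} and of Conti, Faraco and Maggi \cite{CFM}. Here the Ricci bound confines an auxiliary random walk to a bounded interval, and this is the source of the condition $\sum\delta_k^2\le1$.

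\begin{cor}\label{cor1}
Fix $n\ge4$, $K\ge0$ and $i_0>0$. The quantity $\|\Rm\|_{L^{1,q}(B(x,1))}$ is uniformly bounded over all manifolds satisfying \eqref{R} and \eqref{I} if and only if $q\ge2$. The rates in assertions $(ii)$ and $(iii)$ of Theorem \ref{thm1} are optimal.
\end{cor}

Indeed, the case $q\ge2$ follows from Theorem \ref{thm1}. For the rest, apply Theorem \ref{thm2} to a large round sphere with $\kappa=0$, $O=B(x,\frac12)$ and $\delta_k=N^{-1/2}$. Let $N$ be large and $1\le\lambda\le2^{N/2}$. Using the least $k$ such that $c2^kN^{-1/2}-C>\lambda$, we find
\[
\lambda\,\mu_{\tilde g}\{y\in O:\ |\Rm_{\tilde g}|>\lambda\}\ge c'N^{-1/2}.
\]
Hence the $L^{1,q}$ quasi-norm is at least a constant times $N^{1/q-1/2}$. For $p=1-1/N$ and $\Lambda=2^{N/2}$, the integrals in Theorem \ref{thm1} are at least a constant times $\sqrt N$. This proves the corollary.

The assumption \eqref{I} enters the proof of Theorem \ref{thm1} only through the existence of harmonic charts of definite size with a $W^{1,2n}$ bound. We do not know whether it can be replaced by $\mu(B(x,1))\ge v$. By Theorem \ref{thm2}, nothing better than $L^{1,2}$ can hold in that larger class.

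Section \ref{sec2} contains the notation for curvature tensors and three analytic lemmas. We prove Theorem \ref{thm1} in Section \ref{sec3} and Theorem \ref{thm2} in Section \ref{sec4}.

The letters $C$ and $c$ stand for positive constants which may differ at each occurrence. In coordinates, $B_r$ is the Euclidean ball centered at $0$, and $\nabla$, $\Delta=\sum\partial_k^2$, $|\cdot|$ and $\|\cdot\|_p$ refer to the Euclidean structure. We put $\Box=\partial_t-\Delta$. For a kernel $\psi$ on $\R^n$ we write $\psi_t(x)=t^{-n/2}\psi(x/\sqrt t)$, and $\gamma_t$ is the Euclidean heat kernel. Double integrals are over $\R^n\times(0,1]$.

\section{Preliminaries}\label{sec2}

Let $\Sym$ be the space of symmetric $n\times n$ matrices, $\Sym^+$ the cone of non-negative ones and $\mathcal C$ the space of algebraic curvature tensors on $\R^n$. Our sign convention is that $R_{ijij}$ is a sectional curvature. For $h,H\in\Sym$, $R\in\mathcal C$, $\xi\in\R^n$ and a positive definite matrix $b$ with inverse $(b^{jl})$, we set
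\begin{align*}
(h\kn H)_{ijkl}&=h_{ik}H_{jl}+h_{jl}H_{ik}-h_{il}H_{jk}-h_{jk}H_{il},\\
(\xi\wedge R)_{mijkl}&=\xi_mR_{ijkl}+\xi_iR_{jmkl}+\xi_jR_{mikl},\\
\ric_b(R)_{ik}&=b^{jl}R_{ijkl},\qquad \ric:=\ric_I .
\end{align*}
Then
\begin{equation}\label{rickn}
\ric(h\kn H)=(\tr H)h+(\tr h)H-hH-Hh.
\end{equation}
For $i\ne j$ let $E_{ij}=(e_i\otimes e_i)\kn(e_j\otimes e_j)=(e_i\wedge e_j)\otimes(e_i\wedge e_j)$. We have
\begin{equation}\label{Eij}
\ric(E_{ij})=e_i\otimes e_i+e_j\otimes e_j,\qquad |\xi\wedge E_{ij}|\le C\sum_{k\ne i,j}|\xi_k|.
\end{equation}

For a $\mathcal C$-valued field we write $dR=\sum_m e_m\wedge\partial_mR$. Contracting twice the Bianchi identity $dR=0$ gives
\begin{equation}\label{bianchi}
\sum_kT\big(\ric(\partial_kR)\big)e_k=0,\qquad\text{where } T(P):=\tfrac12(\tr P)I-P .
\end{equation}
Let $L$ be the linear operator on $\Sym$-valued fields given by $L(uH)=-\frac12\nabla^2u\kn H$ for scalar functions $u$ and constant $H\in\Sym$. It satisfies $dL=0$. In any coordinate system,
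\begin{equation}\label{RmL}
\Rm=Lg+Q(g,\nabla g),
\end{equation}
where $Q$ is a quadratic form in $\nabla g$ whose coefficients are smooth functions of $g$.

We use the following theorem of Anderson and Cheeger \cite{AC}. Assume \eqref{R} and \eqref{I}, and let $p\in(n,\infty)$ and $\theta>0$. There is $r=r(n,K,i_0,p,\theta)>0$ such that every ball $B(x,r)$ carries harmonic coordinates in which $(1+\theta)^{-1}I\le g\le(1+\theta)I$ and $r^{1-n/p}\|\nabla g\|_p\le\theta$. Take $p=2n$ and rescale by a factor depending only on $n,K,i_0$. We obtain, around each point, a chart in which
\begin{equation}\tag{H}\label{H}
\begin{gathered}
g\text{ is smooth on }B_4,\quad\text{the coordinates are harmonic},\\
\tfrac12I\le g\le2I,\qquad\|\nabla g\|_{L^{2n}(B_4)}\le1,\qquad\Ric\ge-g.
\end{gathered}
\end{equation}
By Morrey's inequality, $g$ is then bounded in $C^{1/2}(B_4)$. Fix $\chi_1\in C_c^\infty(B_3)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $B_2$, and define $\hat g=I+\chi_1(g-I)$ on $\R^n$. We write $\tau_zf=f(\cdot+z)$.

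\begin{lem}\label{lemreg}
Under \eqref{H} there is $C=C(n)$ such that $\|\Ric\|_{L^1(B_3)}\le C$ and
\[
\|\tau_z\nabla\hat g-\nabla\hat g\|_2\le C|z|^{1/4},\qquad z\in\R^n .
\]
\end{lem}

\begin{proof}
Let $\zeta\in C_c^\infty(B_4)$ be non-negative and equal to $1$ on $B_3$. By \eqref{RmL} and one integration by parts, $|\int\zeta\,\Ric_{ii}\,dx|\le C$. The matrix $\Ric+g$ is non-negative, so its norm is at most its trace. This gives the first assertion.

In harmonic coordinates, $g^{kl}\partial_k\partial_lg_{ij}=-2\Ric_{ij}+O(|\nabla g|^2)$. Hence, if $u$ is an entry of $\hat g-I$, the function $f=\partial_k(g^{kl}\partial_lu)$ satisfies $\|f\|_1\le C$. We may assume that $|z|\le\frac12$. Then $v=\tau_zu-u$ belongs to $C_c^\infty(B_4)$ and
\[
\partial_k(g^{kl}\partial_lv)=\tau_zf-f-\partial_k\big((\tau_zg^{kl}-g^{kl})\,\tau_z\partial_lu\big).
\]
By Morrey's inequality, the pairing of the right-hand side with $\phi\in W_0^{1,2n}(B_4)$ is at most $C|z|^{1/2}\|\nabla\phi\|_{2n}$. Let $s$ be the exponent conjugate to $2n$. A uniformly elliptic divergence form operator with uniformly continuous coefficients is an isomorphism from $W^{1,s}_0(B_4)$ onto $W^{-1,s}(B_4)$. The bounds depend only on $n$, $s$, the ellipticity and the modulus of continuity (see e.g.\ \cite{AQ}). Thus $\|\nabla v\|_s\le C|z|^{1/2}$, and $\|\nabla v\|_2^2\le\|\nabla v\|_s\|\nabla v\|_{2n}\le C|z|^{1/2}$.
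\end{proof}

The next lemma is Kato's inequality for vector-valued functions, with its remainder term kept.

\begin{lem}\label{lemkato}
Let $\Gamma$ be a closed cone in a Euclidean space. Let $f:\R^n\times(0,1]\to\Gamma\setminus\{0\}$ be smooth, with
\[
\sup_t\|f(t)\|_1+\iint|\Box f|\,dx\,dt\le C_0 .
\]
Then $s=f/|f|$ satisfies $\iint|f|\,|\nabla s|^2dx\,dt\le C_0$. If $\Psi$ is smooth near $\Gamma\setminus\{0\}$ and positively homogeneous of degree one, then $\iint|\Box\Psi(f)|\,dx\,dt\le C(\Psi,\Gamma)\,C_0$.
\end{lem}

\begin{proof}
We have $|f||\nabla s|^2=\langle s,\Box f\rangle-\Box|f|$. Multiply by a cut-off function $\zeta(x/r)$ and integrate over $\R^n\times[t_0,1]$. The result is at most $\iint|\Box f|+\|f(t_0)\|_1+Cr^{-2}C_0$. Letting $r\to\infty$ and $t_0\to0$ gives the first assertion. Next,
\[
\Box\Psi(f)=D\Psi(f)\Box f-\sum_kD^2\Psi(f)(\partial_kf,\partial_kf).
\]
By homogeneity, $|D\Psi(f)|\le C$, $|D^2\Psi(f)|\le C/|f|$ and $D^2\Psi(f)(f,\cdot)=0$. Since $\partial_kf=s\,\partial_k|f|+|f|\partial_ks$, we obtain $|\Box\Psi(f)|\le C|\Box f|+C|f||\nabla s|^2$.
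\end{proof}

The space $L^{1,2}$ enters through the following lemma. The decomposition by level sets in its proof is the usual one from the theory of tent spaces \cite{CMS}.

\begin{lem}\label{lemlor}
Let $\eta\in C_c^\infty(B_r)$ with $\int\eta=0$. Let $Y$, $Z\ge0$ and $G\ge0$ be measurable on $\R^n\times(0,1]$, with $Z$ bounded and
\[
|Y|^2\le ZG,\qquad\iint G\,\frac{dy\,dt}t\le C_0 .
\]
Suppose that $Z(y,t)\le Z^*(x)$ whenever $|x-y|\le r\sqrt t$, where $\|Z^*\|_{L^{1,\infty}}\le C_0$. Then $f=\int_0^1\eta_t*Y(t)\frac{dt}t$ converges in $L^2$ and $\|f\|_{L^{1,2}}\le C(\eta,C_0)$.
\end{lem}

\begin{proof}
Since $\int\eta=0$, duality and Plancherel's theorem give, for any $X$,
\begin{equation}\label{synth}
\Big\|\int_0^1\eta_t*X(t)\frac{dt}t\Big\|_2^2\le C\iint|X|^2\frac{dy\,dt}t .
\end{equation}
This proves the convergence. For $j\in\mathbb Z$ let $\nu_j$ be the integral of $G\,dy\,dt/t$ over $\{2^j<Z\le2^{j+1}\}$. We may assume that some $\nu_j$ is non-zero. Define $a_J>0$ and $\lambda_J$ by
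\[
a_J^2=\sum_j2^{-|j-J|/2}\nu_j,\qquad\lambda_J=2^Ja_J,\qquad J\in\mathbb Z .
\]
Then $\sum a_J^2\le C$ and $2^{3/4}\le\lambda_{J+1}/\lambda_J\le2^{5/4}$.

Let $f_J$ be defined like $f$, with $Y$ replaced by $Y\mathbf 1_{\{Z\le2^J\}}$. Then $f=f_J$ almost everywhere on $\{Z^*\le2^J\}$. By \eqref{synth}, $\|f_J\|_2^2\le C\sum_{j<J}2^j\nu_j\le C2^Ja_J^2$. Therefore
\[
|\{|f|>\lambda_J\}|\le|\{Z^*>2^J\}|+\lambda_J^{-2}\|f_J\|_2^2\le C2^{-J},
\]
and $\|f\|_{L^{1,2}}^2\le C\sum_J\lambda_{J+1}^24^{-J}\le C\sum_Ja_J^2\le C$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We first construct the non-linear function of the Ricci tensor mentioned in the introduction, and then prove the estimate in a chart. Until the last paragraph of this section, all constants depend only on $n$.

For $P\in\Sym^+\setminus\{0\}$ put $\tau=\tr P$ and
\[
A(P)=\tau^{2-n}\operatorname{adj}T(P),\qquad \overline m(P)=\tau^{-1}P\kn P,
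\]
where $\operatorname{adj}$ denotes the adjugate matrix. Let $\mathcal B(P):\Sym\to\mathcal C$ be the linear map
\[
\mathcal B(P)[X]=4\tau^{-2}\big((PXP)\kn P-\tr(PXP)\,\overline m(P)\big).
\]
For $\eps\in(0,1]$ we define
\begin{equation}\label{defm}
m_\eps(P)=\overline m(P)+\frac{\mathcal B(P)[A(P)^2]}{|A(P)|^2+\eps^2\tau^2},\qquad m_\eps(0)=0,
\end{equation}
where $|A|^2=\tr A^2$. The maps $A$, $\overline m$, $\mathcal B$ and $m_\eps$ are smooth on $\{\tau>0\}$ and homogeneous of degree one.

\begin{lem}\label{lemalg}
For all $P\in\Sym^+\setminus\{0\}$, $\xi\in\R^n$ and $\eps\in(0,1]$,
\begin{enumerate}[(i)]
\item $|\mathcal B(P)|\le C_1|A(P)|$, with $C_1=C_1(n)$;
\item $|\xi\wedge m_\eps(P)|+|\xi|\,|P-\ric(m_\eps(P))|\le C\big(|T(P)\xi|+\eps|P||\xi|\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
By homogeneity and orthogonal invariance we may assume that $\tau=1$ and that $P$ is diagonal, with entries $p_1\ge\dots\ge p_n\ge0$. Then $T=T(P)$ and $A=A(P)$ are diagonal, with entries $t_i=\frac12-p_i$ and $a_i=\prod_{j\ne i}t_j$. For $i\neq k$,
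\begin{equation}\label{titk}
t_i+t_k=\sum_{j\ne i,k}p_j .
\end{equation}

$(i)$ For $j\ge3$ we have $p_j\le\frac13$, so $t_j\ge\frac16$. Hence $|A|\ge c(|t_1|+|t_2|)$. Let $P_*=\frac12(e_1\otimes e_1+e_2\otimes e_2)$. By \eqref{titk}, $|P-P_*|\le2(|t_1|+|t_2|)$. Now $\overline m(P_*)=\frac12E_{12}$. For every $X$, the matrix $P_*XP_*$ is supported in the plane of $e_1,e_2$, so that $(P_*XP_*)\kn P_*=\frac12\tr(P_*XP_*)E_{12}$. Thus $\mathcal B(P_*)=0$, and $|\mathcal B(P)|\le C|P-P_*|\le C|A|$.

$(ii)$ By continuity we may assume that $A\ne0$. The matrix $\Pi=A^2/|A|^2$ has trace one and diagonal entries $\pi_i=a_i^2/|A|^2$. Since $a_it_i=\det T=a_kt_k$, we have
\begin{equation}\label{pit}
\pi_i|t_i|=\frac{|a_i||a_k|}{|A|^2}\,|t_k|\le|t_k|\qquad\text{for all } i,k.
\end{equation}
Let $\delta=\min_k|t_k|$, so that $\delta|\xi|\le|T\xi|$. By \eqref{pit}, $4P\Pi P=(I-2T)^2\Pi=\Pi+O(\delta)$. Hence $\overline m(P)+\mathcal B(P)[\Pi]=\Pi\kn P+O(\delta)$. By $(i)$, the left-hand side differs from $m_\eps(P)$ by at most $C|A|\eps^2/(|A|^2+\eps^2)\le C\eps$. It is therefore enough to prove $(ii)$ with $\Pi\kn P$ in place of $m_\eps(P)$.

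By \eqref{rickn} and \eqref{pit}, $\ric(\Pi\kn P)=P+2\Pi T=P+O(\delta)$. Moreover $\Pi\kn P=\sum_{i\ne j}\pi_ip_jE_{ij}$. If $i,j,k$ are distinct, then \eqref{titk}, the positivity of $P$ and \eqref{pit} give $\pi_ip_j\le\pi_i(t_i+t_k)\le2|t_k|$. By \eqref{Eij},
\[
|\xi\wedge(\Pi\kn P)|\le C\sum_k|t_k\xi_k|\le C|T\xi| .\qedhere
\]
\end{proof}

Assertion $(i)$ has the following consequence. We can write
\begin{equation}\label{comp}
m_\eps(P)=\overline m(P)+\Psi\big(A(P),\mathcal B(P),\eps\tr P\big),\qquad\Psi(A,\mathcal B,a):=\frac{\mathcal B[A^2]}{|A|^2+a^2}.
\end{equation}
For $P\neq0$, the argument of $\Psi$ lies in $\Gamma\setminus\{0\}$, where $\Gamma$ is the closed cone $\{(A,\mathcal B,a):|\mathcal B|\le C_1|A|\}$. The function $\Psi$ is smooth near $\Gamma\setminus\{0\}$, homogeneous of degree one and independent of $\eps$. In particular $|Dm_\eps|\le C$ on $\Sym^+\setminus\{0\}$, uniformly in $\eps$.

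\begin{prop}\label{proploc}
Under \eqref{H} we have $\|\Rm\|_{L^{1,2}(B_1)}\le C(n)$.
\end{prop}

\begin{proof}
Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Set $h=\chi g$ and $P_0=\chi(\Ric+2g)$. By \eqref{RmL}, $\Rm-Lh$ is bounded in $L^1(B_1)$, so it suffices to estimate $Lh$. For $0<t\le1$ let
\[
R(t)=\gamma_t*Lh,\qquad P(t)=\gamma_t*P_0,\qquad b(t)=\gamma_t*\hat g .
\]
These three fields solve the heat equation. Moreover $dR=0$, $P$ is positive definite, and $\frac12I\le b\le2I$. From \eqref{H} and Lemma \ref{lemreg} we get, at each time $t$,
\begin{gather}
|\nabla b|\le Ct^{-1/4},\quad|\tau_zb-b|\le C|z|^{1/2},\quad\|\tau_zb-b\|_2\le C|z|,\quad\|b-\hat g\|_2\le C\sqrt t,\label{bb}\\
\|P\|_1\le C,\qquad\|\nabla P\|_1\le Ct^{-1/2},\qquad\|\nabla R\|_2\le Ct^{-7/8}.\label{PR}
\end{gather}
For the last bound, write the components of $\nabla R$ in terms of $\nabla^2\gamma_t*\nabla h$, and use $\int\nabla^2\gamma_t=0$ and $\|\tau_z\nabla h-\nabla h\|_2\le C|z|^{1/4}$. We call a field $X$ \emph{negligible} if $\|X(t)\|_1\le Ct^{-3/8}$ for $0<t\le1$.

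\medskip
\noindent\underline{Step 1}. We show that
\begin{equation}\label{step1}
\partial_kP-\ric_b(\partial_kR)\quad\text{is negligible.}
\end{equation}
Let $q=\ric_{\hat g}(Lh)-P_0$. By \eqref{RmL}, $q$ is a polynomial of degree at most two in $\nabla g$. Its coefficients are smooth functions of $(x,g)$, compactly supported in $x\in B_2$. By Lemma \ref{lemreg}, $\|\tau_zq-q\|_1\le C|z|^{1/4}$. Hence $\partial_k\gamma_t*q$ is negligible.

What remains of \eqref{step1} is a sum of terms
\[
\int(\partial_k\gamma_t)(x-y)\big(\hat g^{jl}(y)-b^{jl}(x,t)\big)\,\partial_{y_i}\big(v(y)-v(x)\big)\,dy,
\]
where $v$ is a first derivative of an entry of $h$. We integrate by parts, put $y=x+z$ and apply the Cauchy--Schwarz inequality in $x$. The $L^1$ norm of such a term is at most
\[
C\int\Big(|\nabla^2\gamma_t(z)|\,\|\tau_z\hat g-b\|_2+|\nabla\gamma_t(z)|\,\|\nabla\hat g\|_2\Big)\|\tau_zv-v\|_2\,dz .
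\]
Since $\|\tau_z\hat g-b\|_2\le C(|z|+\sqrt t)$, this is at most $Ct^{-1/2+1/8}$, and \eqref{step1} follows.

\medskip
\noindent\underline{Step 2}. We subtract a model tensor from $R$. Let $F=b^{1/2}$, and let $F^*$ denote the pointwise pull-back of covariant tensors by $F$. Put
\[
\tilde P=F^{-1}PF^{-1},\qquad\rho=|\tilde P|,\qquad s=\tilde P/\rho,\qquad V=F^*m_\eps(\tilde P),\qquad U=R-V,
\]
where $\eps=(1+\|\nabla P_0\|_1)^{-1}$. With this choice $\eps\nabla\rho$ is negligible. No constant will depend on $\eps$.

Since $\Box b=0$, every smooth function $\phi$ of $b$ satisfies $|\nabla\phi(b)|\le Ct^{-1/4}$ and $|\Box\phi(b)|\le Ct^{-1/2}$. The product rule and \eqref{PR} give
\[
\|\tilde P\|_1\le C,\qquad\|\nabla\tilde P\|_1\le Ct^{-1/2},\qquad\|\Box\tilde P\|_1\le Ct^{-3/4}.
\]
We apply Lemma \ref{lemkato} to $\tilde P$ and obtain
\begin{equation}\label{energy}
\iint\rho\,|\nabla s|^2dx\,dt\le C .
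\end{equation}
The same lemma gives $\iint|\Box\overline m(\tilde P)|\le C$ and $\iint|\Box f|\le C$ for $f=(A(\tilde P),\mathcal B(\tilde P),\eps\tr\tilde P)$. We apply it a second time, to $f$ and the function $\Psi$ of \eqref{comp}. This yields $\iint|\Box m_\eps(\tilde P)|\le C$. Using the product rule once more, together with $|Dm_\eps|\le C$ and $\Box R=0$, we conclude that
\begin{equation}\label{boxU}
\|V\|_1\le C,\qquad\|\nabla V\|_1\le Ct^{-1/2},\qquad\iint|\Box U|\,dx\,dt\le C .
\end{equation}
As $t\to0$, $\tilde P(t)$ converges in $L^1$ and $b(t)$ converges uniformly. Hence $U(t)$ converges in $L^1$ to $U(0)=Lh-V(0)$, where $\|V(0)\|_1\le C$. It remains to bound $U(0)$ in $L^{1,2}$.

\medskip
\noindent\underline{Step 3}. Let $\mathcal D_bU=\big(dU,\ric_b(\partial_1U),\dots,\ric_b(\partial_nU)\big)$. We claim that
\begin{equation}\label{step3}
|\mathcal D_bU|\le C\rho|\nabla s|+X,\qquad\text{with }X\text{ negligible.}
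\end{equation}
Write $\equiv$ for equality up to terms which satisfy such a bound. The terms in which a derivative falls on $F$ are $O(t^{-1/4}\rho)$, hence negligible. Since $P=\rho F^*s$ and $V=\rho F^*m_\eps(s)$, Step 1 gives
\[
\ric_b(\partial_kR)\equiv\partial_kP\equiv(\partial_k\rho)\,F^*s,\qquad\partial_kV\equiv(\partial_k\rho)\,F^*m_\eps(s).
\]
Let $\xi=F^{-1}\nabla\rho$. At a fixed point $(x,t)$, we apply \eqref{bianchi} to $R$ in the constant $b(x,t)$-orthonormal basis $F(x,t)^{-1}e_k$. This gives $T(s)\xi\equiv0$. On the other hand,
\[
dU=-dV\equiv-F^*\big(\xi\wedge m_\eps(s)\big),\qquad
\ric_b(\partial_kU)\equiv(\partial_k\rho)\,F^*\big(s-\ric(m_\eps(s))\big).
\]
By Lemma \ref{lemalg} $(ii)$, both right-hand sides are bounded by $C(|T(s)\xi|+\eps|\nabla\rho|)$. This proves \eqref{step3}.

\medskip
\noindent\underline{Step 4}. Fix $\psi\in C_c^\infty(\R^n)$ and a multi-index $\beta$ with $|\beta|=3$. Put $Y^\beta(t)=(\partial^\beta\psi)_t*U(t)$ and $\Phi(z)=(1+|z|)^{-n-2}$. We prove that $Y^\beta=Y_1^\beta+Y_2^\beta$, where
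\begin{equation}\label{step4}
|Y_1^\beta(t)|\le C\sqrt t\;\Phi_t*(\rho|\nabla s|),\qquad\|Y_2^\beta(t)\|_1\le Ct^{1/8}.
\end{equation}

For a constant matrix $b_0$ with $\frac12I\le b_0\le2I$, the symbol $\sigma(\xi)$ of $\mathcal D_{b_0}$ is injective on $\mathcal C$ when $\xi\ne0$. To see this, we may take $b_0=I$ and $\xi=e_1$. If $e_1\wedge S=0$, then $S_{ijkl}=0$ whenever $i,j\ne1$. By the symmetries, $S$ is then determined by the components $S_{1j1l}$ with $j,l\ne1$. These equal $\ric(S)_{jl}$. So $\ric(S)=0$ forces $S=0$.

The left inverse $\sigma^+=(\sigma^*\sigma)^{-1}\sigma^*$ is smooth away from $0$ and homogeneous of degree $-1$. The multiplier $\hat\psi(\xi)\xi^\beta\sigma^+(\xi)$ is thus the product of a Schwartz function and a smooth homogeneous symbol of degree two. Its kernel is bounded by $C\Phi$, uniformly in $b_0$. By scaling,
\[
|Y^\beta(x,t)|\le C\sqrt t\;\big(\Phi_t*|\mathcal D_{b_0}U(t)|\big)(x)
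\]
for all $x$, $t$ and $b_0$. We now choose $b_0=b(x,t)$. Replacing $\mathcal D_{b_0}$ by $\mathcal D_b$ inside the convolution produces an error of at most
\[
C\sqrt t\int\Phi_t(z)\,|b(x+z,t)-b(x,t)|\,\big(|\nabla R|+|\nabla V|\big)(x+z,t)\,dz .
\]
By \eqref{bb}, \eqref{PR} and \eqref{boxU}, the $L^1$ norm of this error is at most
\[
C\sqrt t\int\Phi_t(z)\big(|z|\,t^{-7/8}+|z|^{1/2}t^{-1/2}\big)dz\le Ct^{1/8}.
\]
Together with \eqref{step3}, this bounds $|Y^\beta|$ by the sum of $C\sqrt t\,\Phi_t*(\rho|\nabla s|)$ and a non-negative function of $L^1$ norm at most $Ct^{1/8}$. Splitting $Y^\beta$ in proportion to these two terms gives \eqref{step4}.

\medskip
\noindent\underline{Step 5}. We recover $U(0)$ from the fields $Y^\beta$. Choose $\psi\in C_c^\infty(\R^n)$ with
\[
\hat\psi(\xi)=1+\tfrac12|\xi|^2+O(|\xi|^4),
\]
for instance a linear combination of a radial bump function and its Laplacian. Then $(2\partial_t+\Delta)\psi_t=t^{-1}\omega_t$, where $\omega\in C_c^\infty$ and
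\[
\hat\omega(\xi)=\xi\cdot\nabla\hat\psi(\xi)-|\xi|^2\hat\psi(\xi)=O(|\xi|^4).
\]
The moments of $\omega$ of order at most three vanish. So $\omega$ is a sum of fourth derivatives of test functions, and we can write $\omega=\sum_{|\beta|=3}\partial^\beta\eta^\beta$ with $\eta^\beta\in C_c^\infty$ and $\int\eta^\beta=0$. With $\varphi=\psi*\psi$ we get
\[
\frac d{dt}\big(\varphi_t*U\big)=\varphi_t*\Box U+\frac1t\,\omega_t*\psi_t*U
=\varphi_t*\Box U+\frac1t\sum_{|\beta|=3}\eta^\beta_t*Y^\beta .
\]
Integration in $t$ gives
\[
U(0)=\varphi*U(1)-\int_0^1\varphi_t*\Box U\,dt-\sum_\beta\int_0^1\eta_t^\beta*Y_2^\beta\,\frac{dt}t-\sum_\beta\int_0^1\eta_t^\beta*Y_1^\beta\,\frac{dt}t .
\]
The first three terms are bounded in $L^1$, by \eqref{boxU}, \eqref{step4} and $\|R(1)\|_1\le C\|h\|_1$.

To the last term we apply Lemma \ref{lemlor}. By the Cauchy--Schwarz inequality, $|Y_1^\beta|^2\le ZG$ with
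\[
Z=\Phi_t*\rho,\qquad G=Ct\,\Phi_t*(\rho|\nabla s|^2).
\]
By \eqref{energy}, $\iint G\,dy\,dt/t\le C$. Moreover $Z\le C\Phi_t*\gamma_t*|P_0|\le C\Phi_t*|P_0|$. Hence $Z$ is bounded. If $B_r$ contains the supports of the $\eta^\beta$ and $|x-y|\le r\sqrt t$, then $Z(y,t)$ is at most a constant times the Hardy--Littlewood maximal function of $|P_0|$ at $x$. This maximal function is bounded in $L^{1,\infty}$, because $\|P_0\|_1\le C$. We conclude that $\|U(0)\|_{L^{1,2}}\le C$.
\end{proof}

We can now finish the proof of Theorem \ref{thm1}. By \eqref{H} and Proposition \ref{proploc}, there is $r_0=r_0(n,K,i_0)>0$ such that $\|\Rm\|_{L^{1,2}(B(y,r_0))}\le C(n,K,i_0)$ for all $y\in M$. By the Bishop--Gromov inequality, $B=B(x,1)$ has bounded volume and is covered by a bounded number of such balls. This proves $(i)$. Let $v(\lambda)=\mu\{y\in B:|\Rm|>\lambda\}$. The Cauchy--Schwarz inequality gives
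\[
\int_B|\Rm|^pd\mu\le\mu(B)+\int_1^\infty\lambda^{p-1}v(\lambda)\,d\lambda\le\mu(B)+\frac{\|\Rm\|_{L^{1,2}(B)}}{\sqrt{2(1-p)}}
\]
and
\[
\int_B\min(|\Rm|,\Lambda)\,d\mu\le\mu(B)+\int_1^\Lambda v(\lambda)\,d\lambda\le\mu(B)+\|\Rm\|_{L^{1,2}(B)}\sqrt{\log\Lambda}.
\]
These are $(ii)$ and $(iii)$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Fix $\delta_1,\dots,\delta_N$ as in the theorem. By a \emph{walk} we mean a finite binary tree whose nodes are labelled by elements of $\mathcal C$, called positions, subject to two rules. The root has position $0$. The two children of a node with position $X$ have positions $X\pm(e_i\otimes e_i)\kn H$, for some $i$ and some $H\in\Sym$ depending on the node. Each child is chosen with probability $\frac12$. We first build a walk, then realize it by a field $Lh$, and finally insert small copies of $h$ into $M$.

\begin{lem}\label{lemwalk}
There is a walk all of whose positions satisfy $\ric(X)\ge-2I$ and whose final position $X_\infty$ satisfies
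\[
\mathbb P\big(|X_\infty|\ge2^{k-3}\delta_k\big)\ge2^{-k-3},\qquad k=1,\dots,N.
\]
\end{lem}

\begin{proof}
Since $n\ge4$, we can set
\[
S(\beta)=(1+\beta)E_{13}+(1-\beta)E_{14},\qquad D=E_{23}-E_{24},\qquad W=D-E_{13}+E_{14}.
\]
Multiples of $S(\beta)$ and of $D$ are admissible steps, with $i=1$ and $i=2$ respectively. By \eqref{Eij}, $\ric(W)=0$, and $0\le\ric(S(\beta))\le2I$ for $|\beta|\le1$. Also $|W|\ge1$ and
\begin{equation}\label{SDW}
S(\beta)+\vartheta D=S(\beta+\vartheta)+\vartheta W .
\end{equation}

The first step goes to $\pm S(0)$, and the walk ends if the sign is negative. Otherwise we perform at most $N$ rounds. Round $k$ starts at $2^{k-1}S(\beta_{k-1})+w_{k-1}W$, where $\beta_0=w_0=0$, and consists of two steps. Put $\vartheta_k=\delta_k/4$ if $|\beta_{k-1}|<\frac12$, and $\vartheta_k=0$ otherwise. We first add $\pm2^{k-1}\vartheta_kD$. By \eqref{SDW} we arrive at $2^{k-1}S(\beta_k)+w_kW$, where
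\[
\beta_k=\beta_{k-1}\pm\vartheta_k,\qquad w_k=w_{k-1}\pm2^{k-1}\vartheta_k .
\]
Then we add $\pm2^{k-1}S(\beta_k)$. If this sign is negative, the walk ends at $w_kW$. If it is positive, we are at the starting position of round $k+1$. Since $|\beta_k|\le\frac34$, all positions satisfy $\ric(X)\ge-2I$.

Round $k$ is reached with probability $2^{-k}$, independently of the signs of the steps along $D$. Given that it is reached, Kolmogorov's maximal inequality shows that $|\beta_{k-1}|<\frac12$ with probability at least $1-4\sum(\delta_j/4)^2\ge\frac34$. In that case, at least one of the two signs gives $|w_k|\ge2^{k-3}\delta_k$. The walk then ends at $w_kW$ with probability $\frac12$. The product of these probabilities is $\frac3{16}2^{-k}\ge2^{-k-3}$.
\end{proof}

The next lemma is the usual realization of a laminate by nested oscillations, except that we use a strictly convex phase. This gives property $(ii)$, which will control the injectivity radius.

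\begin{lem}\label{lemreal}
There is a constant $\Lambda$, depending on the walk, such that for every $\eta>0$ there exists $h\in C_c^\infty(B_1,\Sym)$ with the following properties.
\begin{enumerate}[(i)]
\item $|\nabla^2h|\le\Lambda$ and $\ric(Lh)\ge-3I$.
\item $\big|\int_\sigma\nabla^2h\,ds\big|\le\eta$ for every line segment $\sigma$.
\item $\big|\{x\in B_1:|Lh|\ge2^{k-3}\delta_k-1\}\big|\ge2^{-k-4}|B_1|$ for $k=1,\dots,N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega\subset B_1$ be open and non-empty, let $1\le i\le n$ and let $\eta'>0$. We claim that there are $u\in C_c^\infty(\Omega)$ and disjoint open sets $\Omega_\pm\subset\Omega$ such that:
\begin{itemize}
\item $\nabla^2u$ stays within $\eta'$ of the segment $[-1,1]\,e_i\otimes e_i$;
\item $|\nabla^2u\mp e_i\otimes e_i|\le\eta'$ on $\Omega_\pm$, and $|\Omega_\pm|\ge(\frac12-\eta')|\Omega|$;
\item $|\int_\sigma\nabla^2u\,ds|\le\eta'$ for every line segment $\sigma$.
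\end{itemize}
Let $\theta>0$ be small and $\phi(x)=x_i+\theta|x|^2$. Take a smooth $1$-periodic function $\Theta$ with $|\Theta''|\le1$, such that $\Theta''$ takes each of the values $\pm1$ on an interval of length $\frac12-\theta$. Take $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on an open set of measure at least $(1-\theta)|\Omega|$. For $u=\nu^{-2}\zeta\,\Theta(\nu\phi)$ we have
\[
\nabla^2u=\zeta\,\Theta''(\nu\phi)\,\nabla\phi\otimes\nabla\phi+O(\nu^{-1}),\qquad\nu\to\infty .
\]
Since $|\nabla\phi-e_i|\le2\theta$ on $B_1$, the function $\nu\phi$ becomes equidistributed modulo $1$. This gives the first two properties for small $\theta$ and large $\nu$. Along every line parametrized by arc length, $\phi''=2\theta$. We expand $\Theta''$, which is smooth with mean zero, in a Fourier series and apply van der Corput's lemma (\cite{St}, Chapter VIII, \S1) to each term. We get $\int_\sigma\nabla^2u\,ds=O(\nu^{-1/2})$, uniformly in $\sigma$. The claim follows.

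Now attach the set $B_1$ to the root of the walk. Suppose that a node carries the set $\Omega$ and has steps $\pm(e_i\otimes e_i)\kn H$. We apply the claim, attach $\Omega_\pm$ to the two children, and attach the field $-2uH$ to the node. Let $h$ be the sum of all these fields. Recall that $L(-2uH)=\nabla^2u\kn H$.

In the rest of the proof, constants depend on the walk. We have $|\nabla^2h|\le\Lambda$ and $|\int_\sigma\nabla^2h\,ds|\le C\eta'$. At each point, $Lh$ is within $C\eta'$ of a segment joining two positions of the walk, and the condition $\ric(X)\ge-2I$ is convex. The sets attached to the leaves are disjoint. On each of them $Lh$ is within $C\eta'$ of the position of the leaf, and its relative measure is at least $1-C\eta'$ times the probability of the leaf. For small $\eta'$, the three properties follow from Lemma \ref{lemwalk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
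\underline{Step 1}. We define the metrics. Choose $a>0$ with $\Ric_g\ge(\kappa+4a)g$. Choose a chart inside $O$, and in it a closed cube $\mathcal Q$ on which $\frac12I\le g\le2I$. These choices do not depend on $N$ or on the $\delta_k$.

Let $h$ be given by Lemma \ref{lemreal}. For small $\ell>0$, let $x_j$ be the points of $4\ell\mathbb Z^n$ such that $x_j+B_{2\ell}\subset\mathcal Q$, and let $F_j=g(x_j)^{1/2}$. Put
\[
h_j(x)=a\ell^2\,F_j\,h\big(F_j(x-x_j)/\ell\big)\,F_j,\qquad\tilde g=g+\sum_jh_j .
\]
The fields $h_j$ are supported in the disjoint ellipsoids $x_j+\ell F_j^{-1}B_1$, whose total measure is at least $c(n)|\mathcal Q|$. We have $|\nabla^2(\tilde g-g)|\le C\Lambda$ and $\|\tilde g-g\|_{C^1}\le C\Lambda\ell$. So $\tilde g\to g$ in $C^{1,\alpha}$ as $\ell\to0$.

\medskip
\noindent\underline{Step 2}. We estimate the curvature. By \eqref{RmL}, on the $j$-th ellipsoid,
\[
\Rm_{\tilde g}(x)=\Rm_g(x)+a\,F_j^*(Lh)\big(F_j(x-x_j)/\ell\big)+o(1),
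\]
uniformly in $x$ and $j$ as $\ell\to0$. On the same set $\tilde g=F_j^*I+o(1)$, and $Lh$ is bounded. Lemma \ref{lemreal} $(i)$ gives $\Ric_{\tilde g}\ge\Ric_g-3ag-o(1)$. Thus $\Ric_{\tilde g}>\kappa\tilde g$ for small $\ell$. Lemma \ref{lemreal} $(iii)$ gives
\[
|\Rm_{\tilde g}|\ge a(2^{k-3}\delta_k-1)-\sup_M|\Rm_g|-1
\]
on a set of measure at least $c(n)|\mathcal Q|2^{-k}$. This is assertion $(ii)$ of the theorem.

\medskip
\noindent\underline{Step 3}. It remains to bound the injectivity radius. Let $\gamma$ be a unit speed $\tilde g$-geodesic of length at most $i_0$ in the chart. Its Euclidean speed is comparable to $1$ and its acceleration is bounded near $\mathcal Q$, because the Christoffel symbols are bounded. Divide the time interval into pieces of length $\ell$. On a piece which meets $\mathcal Q$, the curve stays within $C\ell^2$ of a uniform rectilinear motion, which meets a bounded number of ellipsoids. By Lemma \ref{lemreal} $(ii)$, the integral of $\nabla^2(\tilde g-g)$ over this piece is at most $C\ell\eta+C\ell^2\|\nabla^3h\|_\infty$. Hence
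\begin{equation}\label{geod}
\Big|\int\nabla^2(\tilde g-g)(\gamma(t))\,dt\Big|\le C\big(\eta+\ell\|\nabla^3h\|_\infty\big).
\end{equation}

Take a sequence $\eta_m\to0$. For each $m$ choose $\ell_m\le\eta_m$ so small that Step 2 applies and the right-hand side of \eqref{geod} is at most $2C\eta_m$. Call the resulting metrics $g_m$. Since $\Lambda$ does not depend on $m$, they are bounded in $C^2$ and converge to $g$ in $C^{1,\alpha}$. We claim that $\inj(M,g_m)>i_0$ for large $m$.

Suppose not. By Klingenberg's lemma, along a subsequence, $g_m$ has either a closed geodesic of length at most $2i_0$, or a geodesic of length at most $i_0$ with conjugate endpoints. Call it $\gamma_m$. Its length is bounded away from zero. In the first case this holds because the Christoffel symbols are bounded, and in the second because the curvature is bounded. A subsequence therefore converges in $C^1$ to a non-constant $g$-geodesic $\gamma$. In the first case $\gamma$ is closed, which contradicts $\inj(M,g)>i_0$.

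In the second case, split $\gamma$ into finitely many arcs, each lying either in our chart or in a chart disjoint from $\mathcal Q$. On each arc, the Jacobi equation along $\gamma_m$ is a first order linear system $J_m'=\mathcal A_m(t)J_m$ with uniformly bounded coefficients. Let $\mathcal A$ be the corresponding matrix for $g$ and $\gamma$. Up to terms which tend to zero uniformly, $\mathcal A_m-\mathcal A$ is linear in $\nabla^2(g_m-g)(\gamma_m(t))$, with coefficients that converge uniformly. By \eqref{geod}, applied on all subintervals, $\mathcal A_m\to\mathcal A$ weakly-$*$ in $L^\infty$.

Take Jacobi fields along $\gamma_m$ which vanish at both endpoints and have unit initial derivative. The corresponding solutions $J_m$ are uniformly Lipschitz, so a subsequence converges uniformly. We can then pass to the limit in the integrated equation. We obtain a non-zero Jacobi field along $\gamma$ which vanishes at both endpoints. This again contradicts $\inj(M,g)>i_0$. Hence $\tilde g=g_m$ has all the required properties for large $m$.
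\end{proof}

\end{document}
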